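\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ET}{\mathbb{E}_T}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Existence of invariant measures for the stochastic\\ Navier--Stokes equations in $\R^2$ without friction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Navier--Stokes equations in the whole plane, driven by a localized steady force and a localized additive white noise of arbitrary size, have invariant probability measures. Earlier existence results need a Poincar\'e inequality or a friction term. Without them, the energy balance gives no control on the velocity itself. We work in the homogeneous Sobolev space anchored by the mean velocity on a bounded set, as Guillod and Wittwer did for steady flows. This mean, whose expectation can also be prescribed, is controlled by a new estimate which compares, on time average, the mean velocities at two arbitrarily distant scales. As a consequence, the invariant measures of the damped equations stay bounded as the friction tends to zero, and every invariant measure with finite second moment has a velocity at infinity, which is conserved by the dynamics. Whether this velocity can be prescribed exactly remains open.
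\end{abstract}

\noindent\textbf{Keywords}\quad Stochastic Navier--Stokes equations, Invariant measures, Whole plane\\
\textbf{MSC classes}\quad 76D06, 60H15, 35Q30, 37L40, 76D03

\section{Introduction}

We study the randomly forced Navier--Stokes equations in $\R^2$,
\begin{equation}\label{eq:ns}
\rd u+(u\cdot\nabla u-\Delta u+\nabla p+\alpha u)\,\rd t=f\,\rd t+\rd W,\qquad \nabla\cdot u=0,
\end{equation}
where $f$ is a steady force, $W$ is a Wiener process and $\alpha\in[0,1]$ is a friction coefficient. The case of interest is $\alpha=0$. The first question about the large-time behavior is whether a statistically stationary state, that is an invariant probability measure, exists. The method of Krylov and Bogoliubov answers it in three steps. One constructs a Markov semigroup, one bounds the time averages of a solution in the phase space, and one passes to the limit in the averaged laws.

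In bounded domains this was carried out by \citet{Fl94}. The theory there and on the torus now includes uniqueness and mixing, see \citet{HM06} and \citet{KS12}. In unbounded domains satisfying the Poincar\'e inequality, invariant measures were constructed by \citet{BL06} and \citet{BMO17}, and their ergodicity was studied by \citet{Ne22}. In the whole plane, existence was proven by \citet{BF19} and mixing by \citet{NZ24}, in both cases for $\alpha>0$. All these results rely on the exponential decay of the linear semigroup. To our knowledge, existence has remained open for $\alpha=0$ in $\R^2$.

The difficulty lies in the second step. For $f=0$, the energy balance bounds the time average of $\|\nabla u\|_2^2$, while $\|u\|_2^2$ may grow linearly. In two dimensions the gradient does not control the velocity, even locally. On a time interval of length $T$, one only finds that the mean square of the velocity near the origin is $O(\log T)$. If $\int f\neq0$, even the enstrophy is not bounded by this argument.

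The same difficulty appears for steady flows. \citet{GW18} resolved it for $\int f=0$ by using the mean velocity on a fixed bounded set as an anchor. They added this mean to the norm of the homogeneous Sobolev space, and chose the constant at the far boundary of their approximate problems so that the mean takes a prescribed value. \citet{GKR23} then treated $\int f\ne0$ by estimating the difference between the mean velocities on two circles in terms of the Dirichlet integral. Their estimate was recently sharpened by \citet{KZ26}. Its proof, like the proof by \citet{KPR19} that steady flows have a limit at infinity, rests on the level sets of the vorticity and of the Bernoulli function of a steady flow.

The main result of this paper (Theorem~\ref{thm:existence}) is the existence of invariant measures for \eqref{eq:ns} with $\alpha=0$. We take the anchored space of \citet{GW18} as phase space. Once the local mean is bounded, their idea of tuning a free constant, here the initial velocity, also lets us prescribe its expectation. To bound this mean, we prove a time-dependent counterpart of the estimate of \citet{GKR23} (Proposition~\ref{prop:main}), by a different method. We test the equation for $|\omega|$ with a multiplier of degree zero in the spirit of \citet{Mo68}, oriented at each scale by an auxiliary vector that follows the mean flow with a delay. This controls the mean speed. The direction is then controlled through the circulation, which adapts an idea of \citet{GiW78}.

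\paragraph{Notations}
We write $\jx=(1+|x|^2)^{1/2}$, $n=x/|x|$, $a^\perp=(-a_2,a_1)$ and $a\times b=a^\perp\cdot b$. The vorticity is $\omega=\curl u$, the norm of $L^p(\R^2)$ is $\|\cdot\|_p$, and $\mathbb P$ is the Leray projection. We fix a bounded set $\Sigma$ of positive measure, denote by $\bar u$ the mean of $u$ on $\Sigma$, and set
\[
X=\{u\in L^2_{\rm loc}(\R^2):\ \nabla\cdot u=0,\ \nabla u\in L^2\},\qquad \|u\|_X^2=\|\nabla u\|_2^2+|\bar u|^2 .
\]
The space $\cW$ consists of the divergence-free fields $g$ for which $\|g\|_\cW^2=\|g\|_2^2+\|\jx^2\curl g\|_{H^1}^2$ is finite. For a random process $Y$ we put $\ET Y=\frac1T\int_0^T\E Y(t)\,\rd t$. Unless stated otherwise, constants $C$ and those implied by $\lesssim$ and $O(\cdot)$ depend only on $\Sigma$, $f$ and the covariance of $W$.

\section{Main results}

Throughout the paper we assume that
\begin{equation}\label{eq:H}
\jx^2f\in H^1(\R^2),\qquad W=\sum_l g_l\,\beta_l,\qquad \sum_l\|g_l\|_\cW^2<\infty,
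\end{equation}
where the $\beta_l$ are independent standard Brownian motions. No smallness, symmetry or nondegeneracy is required, and $\int f$ may be nonzero.

Since the elements of $X$ do not decay, the pressure has to be specified. For $u\in X$ we define
\[
\Pi(u)=\nabla(-\Delta)^{-1}(\partial_iu_j\,\partial_ju_i),
\]
by convolution with $-x/(2\pi|x|^2)$. This is the usual pressure gradient for flows of finite energy. It excludes spurious solutions driven by a uniform pressure gradient.

\begin{defn}\label{def:sol}
Given $u_0\in X$ and a continuous path $W:[0,\infty)\to\cW$ with $W(0)=0$, a function $u:[0,\infty)\to X$ is a solution of \eqref{eq:ns} if
\begin{enumerate}
\item $u$ is weakly continuous in $X$;
\item $\nabla\omega\in L^2(0,T;L^2(\R^2))$ for all $T$;
\item for all $t$, the following identity holds in $L^2_{\rm loc}(\R^2)$:
\[
u(t)=u_0+\int_0^t\bigl(\Delta u-u\cdot\nabla u-\Pi(u)-\alpha u+\mathbb Pf\bigr)\,\rd s+W(t).
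\]
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:wp}
For all such data there is a unique solution. If $\alpha_m\to\alpha$, $u_{0,m}\rightharpoonup u_0$ weakly in $X$, and $W_m\to W$ locally uniformly in $\cW$, then $u_m(t)\rightharpoonup u(t)$ weakly in $X$ for all $t$.
\end{prop}

By uniqueness and the independence of the increments of $W$, the formula $P^\alpha_t\varphi(u_0)=\E\varphi(u(t))$ defines a Markov semigroup on $X$. We write $P_t=P_t^0$. Our main result is the following.

\begin{thm}\label{thm:existence}
For every $\mu\in\R^2$, the semigroup $P_t$ has an invariant probability measure $\nu_\mu$ on $X$ such that
\[
\int\bar u\,\rd\nu_\mu=\mu,\qquad \int\|u-\mu\|_X^2\,\rd\nu_\mu\le C(1+|\mu|)^{4/3}.
\]
\end{thm}

\begin{rem}
In general one cannot work with flows of finite energy. If an invariant measure satisfies $\int\|u\|_2^2\,\rd\nu<\infty$, then testing \eqref{eq:ns} with $\nabla^\perp(x_i\chi(x/R))$, where $\chi$ is a cutoff, and letting $R\to\infty$ gives $\int f=0$.
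\end{rem}

The theorem is deduced from a bound on the Cauchy problem.

\begin{thm}\label{thm:averages}
Let $\alpha=0$, $c\in\R^2$, and let $u_0\in c+H^1(\R^2)$ be divergence-free. Then for all $T\ge4+\|u_0-c\|_{H^1}^2$,
\[
\ET\|u-c\|_X^2\le C(1+|c|)^{4/3}.
\]
\end{thm}

\begin{rem}
This is a nonlinear effect, even for $W=0$. For the Stokes system with $u_0=0$, $W=0$ and $\int f\ne0$, both $\|\nabla u(t)\|_2^2$ and $|\bar u(t)|$ grow like $\log t$.
\end{rem}

The friction used in earlier works can also be removed by a limit.

\begin{thm}\label{thm:friction}
For $\alpha\in(0,1]$, let $\nu^\alpha$ be an invariant measure of $P_t^\alpha$ with $\int\|u\|_{H^1}^2\,\rd\nu^\alpha<\infty$. Then $\int\|u\|_X^2\,\rd\nu^\alpha\le C$, with $C$ independent of $\alpha$. Along any sequence $\alpha\to0$, a subsequence of these measures converges weakly on $L^2(\jx^{-3}\rd x)$ to an invariant measure of $P_t$.
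\end{thm}

Finally, although a general element of $X$ has no limit at infinity, a stationary flow has one.

\begin{thm}\label{thm:infinity}
Let $\nu$ be any invariant measure of $P_t$ with $\int\|u\|_X^2\,\rd\nu<\infty$. There exists $u_\infty\in L^2(X,\nu;\R^2)$ such that
\[
\lim_{r\to\infty}\int\Bigl(\frac1{2\pi r}\int_{|x|=r}|u-u_\infty|^2\Bigr)\rd\nu=0 .
\]
For the stationary solution with law $\nu$ and each $t$, we have $u_\infty(u(t))=u_\infty(u(0))$ almost surely. Moreover, $P_t$ has infinitely many mutually singular invariant measures.
\end{thm}

We close this section with some comments. For $W=0$, Dirac masses at steady solutions are invariant, so existence in that case is contained in \citet{GW18} and \citet{GKR23} for the forces they consider. For a steady flow, the anchor fixes the local mean completely. In the presence of noise the local mean is a random process, and Theorem~\ref{thm:existence} says that it does not wander off to infinity.

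By Theorem~\ref{thm:infinity}, an ergodic invariant measure with finite second moment has a deterministic velocity at infinity. We do not claim that $\nu_\mu$ is ergodic. We also do not prove that every velocity at infinity is attained, which is open for general data already in the steady case \citep{GKR23}, nor that this velocity determines the measure.

\section{Function spaces}

We recall from \citet[Section 3]{GW18} that $X$ is a Hilbert space, that smooth divergence-free fields of compact support are dense in it, and that the Hardy inequality
\begin{equation}\label{eq:hardy}
\Bigl\|\frac{u}{\jx\log(2+|x|)}\Bigr\|_2\lesssim\|u\|_X
\end{equation}
holds. In particular $X$ is separable and compactly embedded in $L^2(\jx^{-3}\rd x)$.

By \citet{CLMS93}, the function $\partial_iu_j\partial_ju_i=-2\det\nabla u$ belongs to the Hardy space $\mathcal H^1$, so $\|\Pi(u)\|_2\lesssim\|\nabla u\|_2^2$. Jacobians are weakly continuous in the sense of distributions, hence $\Pi$ is sequentially weakly continuous from $X$ to $L^2$.

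We now introduce the mean velocities at dyadic scales. Let $\chi$ be smooth, radial and nonincreasing, with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$. For $k\ge0$ let
\[
r_k=2^k,\quad \eps_k=r_k^{-1/3},\quad \chi_k=\chi(\cdot/r_k),\quad \psi_k=\chi_{k+1}-\chi_k,\quad \phi_k=\frac{|\nabla\chi_k|}{2\pi|x|}.
\]
Then $\int\phi_k=1$, and $\phi_k$ and $\psi_k$ are supported in $A_k=\{r_k/2<|x|<8r_k\}$. For $u\in X$ we set
\[
V_k=\int\phi_ku,\qquad J_k=V_{k+1}-V_k,\qquad d_k^2=r_k\int_{|x|>r_k/2}\frac{|\nabla u|^2}{|x|}.
\]
The Poincar\'e inequality and the summation of a geometric series give
\begin{equation}\label{eq:dk}
\|\nabla u\|_{L^2(A_k)}+r_k^{-1}\|u-V_k\|_{L^2(A_k)}\lesssim d_k,\qquad \sum_{k\ge i}d_k^2\le4\int_{|x|>r_i/2}|\nabla u|^2 .
\end{equation}

\begin{lem}\label{lem:means}
For $u\in X$ we have
\begin{equation}\label{eq:J}
J_k=\frac1{2\pi}\int\omega\,\psi_k\,\frac{n^\perp}{|x|},\qquad |J_k|\lesssim d_k,\qquad |V_k-\bar u|\lesssim\sqrt{1+k}\,\|\nabla u\|_2 .
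\end{equation}
If $u$ is a solution, then $\rd V_k=b_k\,\rd t+\rd\int\phi_kW$, where
\begin{equation}\label{eq:drift}
r_k|b_k|\lesssim(d_k+\alpha r_k)|V_k|+d_k^2+\eps_k,\qquad \sum_l\Bigl|\int\phi_kg_l\Bigr|^2\lesssim r_k^{-2}.
\end{equation}
\end{lem}

\begin{proof}
Since $\Delta u=\nabla^\perp\omega$, the mean $U(r)$ of $u$ on the circle of radius $r$ satisfies $2\pi rU'(r)=\int_{|x|=r}\omega n^\perp$. As $V_k=-\int U\chi_k'\,\rd r$, the formula for $J_k$ follows. The two bounds in \eqref{eq:J} follow from \eqref{eq:dk} and $|V_0-\bar u|\lesssim\|\nabla u\|_2$.

For the drift, \eqref{eq:dk} gives
\[
\Bigl|\int\phi_k\Delta u\Bigr|\lesssim\frac{d_k}{r_k^2},\qquad \Bigl|\int\phi_k\,u\cdot\nabla u\Bigr|\lesssim\frac{(|V_k|+d_k)d_k}{r_k}.
\]
The function $\phi_k$ is radial and vanishes for $|x|<r_k$. By Newton's theorem, $\nabla(-\Delta)^{-1}\phi_k$ vanishes there too, and is bounded by $1/(2\pi|x|)$ elsewhere. Hence $|\int\phi_k\Pi(u)|\lesssim d_k^2/r_k$. Finally $|\int\phi_k\mathbb Pf|\le\|\phi_k\|_3\|\mathbb Pf\|_{3/2}\lesssim r_k^{-4/3}$, and $\|\phi_k\|_2\lesssim r_k^{-1}$.
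\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
We argue for a fixed path on $[0,T]$. In this proof, constants may also depend on $T$, and on upper bounds for $\|u_0\|_X$ and $\sup_{[0,T]}\|W\|_\cW$.

\emph{A priori bound.} If $u_0\in H^1$, the classical two-dimensional theory applied to $u-W$ provides a global solution in $C([0,T];H^1)\cap L^2(0,T;H^2)$. Let $Z(t)=2+\sup_{s\le t}\|\nabla u(s)\|_2$. For given $t$, choose $k$ with $Z(t)\le r_k<2Z(t)$. By \eqref{eq:drift}, $|b_k|\lesssim|V_k|+Z(t)$ on $[0,t]$. Gr\"onwall's lemma and \eqref{eq:J} then yield
\[
\|u(t)\|_X^2\lesssim Z(t)^2\log Z(t).
\]
With $\gamma=\curl W$, the function $\zeta=\omega-\gamma$ satisfies
\[
\partial_t\zeta+u\cdot\nabla\zeta-\Delta\zeta+\alpha\zeta=\nabla\cdot(\nabla\gamma-u\gamma)-\alpha\gamma+\curl f .
\]
Since $\|u\gamma\|_2\lesssim\|u\|_X$ by \eqref{eq:hardy} and Sobolev's inequality, we obtain
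\[
Z(t)^2+\int_0^t\|\nabla\omega\|_2^2\lesssim1+\int_0^tZ^2\log Z .
\]
Osgood's lemma now bounds $\sup_{[0,T]}\|u\|_X$ and $\int_0^T\|\nabla\omega\|_2^2$.

\emph{Existence.} Approximate $u_0$ in $X$ by fields of compact support. The corresponding functions $u-W$ are bounded in $L^\infty(0,T;X)$ and in $H^1(0,T;L^2_{\rm loc})$, so a subsequence converges in $C([0,T];L^2_{\rm loc})$. By the weak continuity of $\Pi$, the limit is a solution, and it satisfies the same bounds.

\emph{Uniqueness.} We use an energy estimate with Muckenhoupt weights, as in \citet{FL20}. Let $u$ and $u'$ be two solutions with the same data, and put $w=u-u'$, $\theta=\jx^{-1/2}$ and
\[
N=1+\|u\|_X+\|u'\|_X+\|\nabla\omega\|_2+\|\nabla\omega'\|_2\in L^2(0,T).
\]
Means of elements of $X$ on unit balls grow at most logarithmically, so $|u|+|u'|\lesssim N\jx^{1/4}$. The equation therefore gives $\partial_t(e^{\alpha t}w)\in L^2(0,T;L^2(\theta\,\rd x))$, and $w$ is continuous with values in $L^2(\theta\,\rd x)$.

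The Riesz transforms $R_i$ are bounded on $L^2(\jx^{-1}\rd x)$, because $\jx^{-1}$ is an $A_2$ weight \citep[Chapter V]{St93}. Thus $\pi=R_iR_j(u_iw_j+w_iu_j')$ satisfies
\[
\|\jx^{-1/2}\pi\|_2\lesssim N\|\theta^{1/2}w\|_2 .
\]
The field $\Pi(u)-\Pi(u')-\nabla\pi$ is harmonic and its averages at large scales tend to zero, so it vanishes. Testing the equation for $w$ with $\theta w$ gives
\[
\frac{\rd}{\rd t}\int\theta|w|^2+2\int\theta|\nabla w|^2\le\int|w|^2\bigl(|\Delta\theta|+|u||\nabla\theta|+2\theta|\nabla u'|\bigr)+2\int|\pi||w||\nabla\theta| .
\]
By Ladyzhenskaya's inequality for $\theta^{1/2}w$, the right-hand side is at most $\int\theta|\nabla w|^2+CN^2\int\theta|w|^2$. Hence $w=0$.

\emph{Continuity.} The compactness argument used for existence applies to the sequence $u_m$, and uniqueness identifies its limit.
\end{proof}

The next lemma is the Krylov--Bogoliubov argument for weak topologies, which is due to \citet{MS99}.

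\begin{lem}\label{lem:KB}
Let $\alpha_m\to0$ and let $\nu_m$ be probability measures on $X$ with $\sup_m\int\|u\|_X^2\,\rd\nu_m<\infty$. Assume that $\int(P_t^{\alpha_m}\varphi-\varphi)\,\rd\nu_m\to0$ for all $t$ and all bounded Borel functions $\varphi$. Then a subsequence converges weakly on $L^2(\jx^{-3}\rd x)$ to an invariant measure $\nu$ of $P_t$. Along this subsequence, for every $\mu\in\R^2$,
\[
\int\bar u\,\rd\nu=\lim\int\bar u\,\rd\nu_m,\qquad \int\|u-\mu\|_X^2\,\rd\nu\le\liminf\int\|u-\mu\|_X^2\,\rd\nu_m .
\]
\end{lem}

\begin{proof}
Closed balls of $X$ are compact in $H=L^2(\jx^{-3}\rd x)$, and on them the topology of $H$ is the weak topology of $X$. Prokhorov's theorem gives the limit $\nu$. The two displayed relations follow from uniform integrability and lower semicontinuity.

Let $\varphi$ be bounded and continuous on $H$. By Proposition~\ref{prop:wp} and dominated convergence, on each ball the function $P_t\varphi$ is continuous and $P_t^{\alpha_m}\varphi\to P_t\varphi$ uniformly. The complement of a large ball has small measure, uniformly in $m$. Extending $P_t\varphi$ from such a ball by Tietze's theorem, we deduce that $\int P_t^{\alpha_m}\varphi\,\rd\nu_m\to\int P_t\varphi\,\rd\nu$. Hence $\int P_t\varphi\,\rd\nu=\int\varphi\,\rd\nu$.
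\end{proof}

\section{Proof of the velocity estimate}

The Cauchy--Schwarz inequality and \eqref{eq:J} give $|V_i-V_j|^2\lesssim(j-i)\|\nabla u\|_2^2$. The aim of this section is to remove the factor $j-i$ on time average.

\begin{prop}\label{prop:main}
Let $u$ be a solution whose initial datum is independent of $W$, and assume that $\ET\|u\|_X^2<\infty$. Let $0\le i\le j$ satisfy $r_j\le T$ and $\alpha r_j^2\le4$. Put
\[
\kappa^2=\eps_i+\ET\int_{|x|>r_i/2}|\nabla u|^2,\qquad \vartheta=\frac{r_j}T\Bigl(1+\E\|\nabla u(0)\|_2+\E\|\nabla u(T)\|_2\Bigr).
\]
Then, with a constant independent of $i$, $j$, $T$ and $\alpha$,
\[
\ET|V_i-V_j|^2\lesssim\kappa^2+\kappa\min_{i\le k\le j}\bigl(\ET|V_k|^2\bigr)^{1/2}+\vartheta .
\]
\end{prop}

We keep these hypotheses for the rest of the section, assume $i<j$, and let $k$ range over $i,\dots,j$. Note that $\alpha r_k\lesssim\eps_k$. We write
\[
A=\max_{i\le k\le j}\bigl(\ET|V_k|^2\bigr)^{1/2},\qquad \cE=\kappa^2+\kappa A+\vartheta .
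\]
All the stochastic integrals below have bounded integrands, so their expectations vanish.

The direction of $V_k$ can turn arbitrarily fast when $V_k$ is small. We therefore replace it by the solution $e_k$ of
\begin{equation}\label{eq:e}
r_k\dot e_k=V_k-v_ke_k,\qquad e_k(0)=\frac{V_k(0)}{v_k(0)},\qquad\text{where}\quad v_k=\sqrt{|V_k|^2+\eps_k^2}.
\end{equation}
The process $e_k$ is adapted, continuously differentiable, and satisfies $|e_k|\le1$. We set $m_k=|V_k-v_ke_k|=r_k|\dot e_k|$. The triangle inequality and \eqref{eq:J} give
\begin{gather}
v_k(1-|e_k|)\le m_k+\eps_k,\qquad \bigl|V_k-|V_k|e_k\bigr|\le m_k+\eps_k,\label{eq:e1}\\
|V_k|\,|e_k-e_{k-1}|\lesssim m_k+m_{k-1}+d_{k-1}+\eps_k\qquad(k>i).\label{eq:e2}
\end{gather}

\begin{lem}\label{lem:delay}
We have $\ET m_k^2\lesssim\ET d_k^2+\eps_k$.
\end{lem}

\begin{proof}
We drop the index $k$. Consider the function
\[
Y(V,e)=\tfrac12v\,(1+|e|^2)-V\cdot e\ge0,\qquad v=\sqrt{|V|^2+\eps^2}.
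\]
We have $\nabla_eY=ve-V$, so $r\,\nabla_eY\cdot\dot e=-m^2$. Moreover
\[
\nabla_VY=\Bigl(\frac Vv-e\Bigr)-\frac Vv\,\frac{1-|e|^2}2 .
\]
By \eqref{eq:e1}, it follows that
\[
|\nabla_VY|\le\min\Bigl(2,\frac{2m+\eps}v\Bigr),\qquad |\nabla_V^2Y|\lesssim\frac1\eps .
\]
It\^o's formula and \eqref{eq:drift} give, up to a martingale,
\[
r\,\rd Y\le-m^2\,\rd t+C\Bigl((m+\eps)(d+\eps)+d^2+\eps+\frac1{r\eps}\Bigr)\rd t .
\]
Here $1/(r\eps)=\eps^2$. Initially $Y=\eps^2/(2v)\le\eps$, and $r\le T$. We integrate, take the expectation, and absorb the terms linear in $m$.
\end{proof}

Most of the errors below are bounded by
\[
q_k=d_k^2+m_k^2+\eps_k+\eps_k|V_k|(1+d_k).
\]
By \eqref{eq:dk} and Lemma~\ref{lem:delay}, and since $\sum_{k\ge i}\eps_k\lesssim\eps_i\le\min(\kappa,\kappa^2)$,
\begin{equation}\label{eq:q}
\sum_{k=i}^j\ET(d_k^2+m_k^2+\eps_k)\lesssim\kappa^2,\qquad \sum_{k=i}^j\ET q_k\lesssim\kappa^2+\kappa A .
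\end{equation}
We first control the component of $J_k$ along the mean flow.

\begin{lem}\label{lem:speed}
We have $\displaystyle\sum_{k=i}^{j-1}\ET|V_k\cdot J_k|\lesssim\cE$.
\end{lem}

\begin{proof}
\emph{Step 1: the transported quantity.} Let $a=\jx^{-3}$, $B=\sqrt{\omega^2+a^2}$ and $\gamma_l=\curl g_l$. The vorticity satisfies
\begin{equation}\label{eq:vort}
\rd\omega+(u\cdot\nabla\omega-\Delta\omega+\alpha\omega)\,\rd t=\curl f\,\rd t+\sum_l\gamma_l\,\rd\beta_l .
\end{equation}
The function $B$ is jointly convex in $(\omega,a)$, its first derivatives in these variables are bounded by $1$, and $\partial_\omega^2B\le1/a$. Therefore It\^o's formula gives
\begin{equation}\label{eq:B}
\rd B+(u\cdot\nabla B-\Delta B)\,\rd t\le S\,\rd t+\frac\omega B\sum_l\gamma_l\,\rd\beta_l,
\end{equation}
where
\[
S=|\curl f|+|u||\nabla a|+|\Delta a|+\frac1{2a}\sum_l\gamma_l^2 .
\]
This inequality is meant against nonnegative, compactly supported test functions which are adapted, smooth in $x$ and $C^1$ in $t$. It is justified by mollifying \eqref{eq:vort} in $x$, since $\omega\in L^2(0,T;H^1)$ and $u\in L^2(0,T;L^\infty_{\rm loc})$. From \eqref{eq:H} and \eqref{eq:dk} we get
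\begin{equation}\label{eq:Bk}
\frac1{r_k}\int_{A_k}B\lesssim d_k+\eps_k,\qquad \frac1{r_k}\int_{A_k}B|u-V_k|\lesssim(d_k+\eps_k)d_k,
\end{equation}
and $\int_{A_k}S\lesssim r_k^{-1}(1+|V_k|+d_k)\lesssim q_k$.

\emph{Step 2: the multiplier.} For $|e|\le1$, $0<\eps\le1$ and $x\ne0$, let
\[
\xi=e\cdot n,\qquad \eta=e\times n,\qquad \rho=\sqrt{\eta^2+\eps^2},\qquad K(x,e,\eps)=3-\xi(3-\rho).
\]
Then $0\le K\le6$, the function $K$ is uniformly Lipschitz in $(e,\eps)$, and
\[
|\nabla K|\lesssim|x|^{-1},\qquad |\nabla^2K|\lesssim\eps^{-1}|x|^{-2}.
\]
We have $e\cdot\nabla\xi=\eta^2/|x|$ and $e\cdot\nabla\eta=-\xi\eta/|x|$. Since $\rho(3-\rho)\ge\eta^2$ and $\eta^2/\rho\ge|\eta|-\eps$,
\[
-|x|\,e\cdot\nabla K=\frac{\eta^2}\rho\bigl(\rho(3-\rho)+\xi^2\bigr)\ge(|\eta|-\eps)|e|^2 .
\]
Let $K_k=K(\cdot,e_k,\eps_k)$. By \eqref{eq:e1}, $v_k|e_k\times n||e_k|^2\ge|V_k\times n|-3m_k-2\eps_k$. Writing $u=v_ke_k+(V_k-v_ke_k)+(u-V_k)$, we obtain
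\[
-|x|\,u\cdot\nabla K_k\ge|V_k\times n|-C\bigl(m_k+|u-V_k|+\eps_k+\eps_k|V_k|\bigr).
\]
We multiply by $B\psi_k/|x|$ and integrate. Since $B\ge|\omega|$, the formula \eqref{eq:J} and the bounds \eqref{eq:Bk} give
\begin{equation}\label{eq:positive}
-\int B\psi_k\,u\cdot\nabla K_k\ge2\pi|V_k\cdot J_k|-Cq_k .
\end{equation}

\emph{Step 3: summation over the scales.} We test \eqref{eq:B} with $\cK=\sum_{k=i}^{j-1}\psi_kK_k\ge0$. The term at time $T$ has a favorable sign, and the term at time $0$ satisfies $\frac1T\E\int B\cK\lesssim\vartheta$. Hence
\begin{equation}\label{eq:morawetz}
-\ET\int B\,u\cdot\nabla\cK\le C\vartheta+\ET\int\Bigl(B|\partial_t\cK|+B|\Delta\cK|+S\cK\Bigr).
\end{equation}
We have $|\partial_t(\psi_kK_k)|\lesssim m_k/r_k$ and $|\Delta(\psi_kK_k)|\lesssim1/(\eps_kr_k^2)=\eps_k^2/r_k$. By \eqref{eq:Bk}, the last integral in \eqref{eq:morawetz} is at most $C\sum_kq_k$.

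It remains to estimate the terms on the left in which the derivative falls on $\psi_k$. Summation by parts gives
\[
\sum_{k=i}^{j-1}K_k\nabla\psi_k=K_{j-1}\nabla\chi_j-K_i\nabla\chi_i+\sum_{k=i+1}^{j-1}(K_{k-1}-K_k)\nabla\chi_k .
\]
For $i<k<j$ we use $|K_{k-1}-K_k|\lesssim\min(1,|e_k-e_{k-1}|+\eps_k)$, together with \eqref{eq:e2} and \eqref{eq:Bk}, to get
\[
\int B\,|K_{k-1}-K_k|\,|u||\nabla\chi_k|\lesssim(d_k+\eps_k)\bigl(d_k+|V_k||e_k-e_{k-1}|+\eps_k|V_k|\bigr)\lesssim q_{k-1}+q_k .
\]
For the two end terms $k=i$ and $k=j$,
\[
\ET\int B|u||\nabla\chi_k|\lesssim\ET\bigl[(d_k+\eps_k)(|V_k|+d_k)\bigr]\lesssim\kappa A+\kappa^2 .
\]
The lemma follows by combining these bounds with \eqref{eq:positive}, \eqref{eq:morawetz} and \eqref{eq:q}.
\end{proof}

For the transverse component of $J_k$, an estimate without absolute values will be enough.

\begin{lem}\label{lem:direction}
We have $\displaystyle\sum_{k=i}^{j-1}\bigl|\ET\bigl[(e_k\times e_j)(V_k\times J_k)\bigr]\bigr|\lesssim\cE$.
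\end{lem}

\begin{proof}
Let $h_k$ be the compactly supported radial function with $\nabla h_k=-\psi_kn/|x|$, and let
\[
\Gamma_k=\int\omega h_k=-\int(u-V_k)\cdot\nabla^\perp h_k .
\]
By \eqref{eq:dk}, $|\Gamma_k|\lesssim r_kd_k$. By \eqref{eq:J} and the identity $V\times n^\perp=V\cdot n$,
\[
\int\omega\,u\cdot\nabla h_k=-2\pi\,V_k\times J_k+O(d_k^2).
\]
Moreover $|\int\omega\Delta h_k|\lesssim d_k/r_k$, $|\int h_k\curl f|\lesssim1/r_k$ and $\alpha|\Gamma_k|\lesssim\eps_kd_k$. Testing \eqref{eq:vort} with $h_k$ thus gives, up to a martingale,
\[
2\pi\,V_k\times J_k\,\rd t=-\rd\Gamma_k+O(d_k^2+\eps_k)\,\rd t .
\]
We multiply by the adapted $C^1$ process $e_k\times e_j$ and integrate by parts in time. The boundary terms sum to $O(\vartheta)$, because $\sum_{k<j}r_kd_k\lesssim r_j\|\nabla u\|_2$. The remaining terms are bounded by
\[
\sum_k\ET\bigl[|\Gamma_k|(|\dot e_k|+|\dot e_j|)\bigr]\lesssim\sum_k\ET\bigl[d_k(m_k+2^{k-j}m_j)\bigr]\lesssim\kappa^2 .\qedhere
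\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Since $|V_{k+1}|^2-|V_k|^2=2V_k\cdot J_k+|J_k|^2$, Lemma~\ref{lem:speed} gives
\begin{equation}\label{eq:speeds}
\ET\bigl(|V_i|-|V_j|\bigr)^2\le\ET\bigl||V_i|^2-|V_j|^2\bigr|\lesssim\cE .
\end{equation}
To compare the directions, consider
\[
G(V)=|V|^2-|V|\,V\cdot e_j .
\]
Its gradient is uniformly Lipschitz, and $\bigl|V-|V|e_j\bigr|^2\le2G(V)$ because $|e_j|\le1$. Writing $V=|V|\hat V$ with $|\hat V|=1$, we compute
\[
\nabla G(V)\cdot J=2(1-\hat V\cdot e_j)\,V\cdot J-(\hat V\times e_j)(V\times J).
\]
By \eqref{eq:e1}, replacing $\hat V_k$ by $e_k$ in the last term costs at most $(m_k+\eps_k)|J_k|$. Therefore
\[
G(V_{k+1})-G(V_k)=-(e_k\times e_j)(V_k\times J_k)+O\bigl(|V_k\cdot J_k|+q_k\bigr).
\]
Again by \eqref{eq:e1}, $G(V_j)\le|V_j|(m_j+\eps_j)$, so $\ET G(V_j)\lesssim\kappa A$. Summing over $k$ and using Lemmas~\ref{lem:speed} and~\ref{lem:direction}, we obtain $\ET G(V_i)\lesssim\cE$. Now
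\[
|V_i-V_j|\le\bigl|V_i-|V_i|e_j\bigr|+\bigl||V_i|-|V_j|\bigr|+m_j+\eps_j ,
\]
so with \eqref{eq:speeds} we conclude that $\ET|V_i-V_j|^2\lesssim\cE$.

The same bound holds for every pair of indices between $i$ and $j$, since the corresponding $\kappa$, $A$ and $\vartheta$ are no larger. If $A_*$ denotes the minimum in the statement, it follows that $A\le A_*+C\sqrt\cE$. Then $\cE\le\kappa^2+\kappa A_*+C\kappa\sqrt\cE+\vartheta$, and Young's inequality finishes the proof.
\end{proof}

\section{Proof of existence}

\begin{proof}[Proof of Theorem~\ref{thm:averages}]
The field $u-c$ solves the Navier--Stokes equations with the additional skew-symmetric term $c\cdot\nabla$. By uniqueness, it is the classical solution with values in $H^1$. It\^o's formula \citep[see][Chapter 2]{KS12} gives the energy and enstrophy balances
\begin{gather*}
\E\|u(t)-c\|_2^2+2\int_0^t\E\|\nabla u\|_2^2=\|u_0-c\|_2^2+t\sum_l\|g_l\|_2^2+2\int_0^t\E\int f\cdot(u-c),\\
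\E\|\nabla u(t)\|_2^2\le\|\nabla u_0\|_2^2+Ct .
\end{gather*}
In particular $N=(\ET\|u-c\|_X^2)^{1/2}$ is finite. By \eqref{eq:hardy}, $|\int f\cdot(u-c)|\lesssim\|u-c\|_X$. Hence, by the assumption on $T$,
\begin{equation}\label{eq:energy}
\frac1T\sup_{t\le T}\E\|u(t)-c\|_2^2+\ET\|\nabla u\|_2^2\lesssim1+N .
\end{equation}

We apply Proposition~\ref{prop:main} with $i=0$ and $\sqrt T\le r_j<2\sqrt T$. The enstrophy balance gives $\vartheta\lesssim1$. By \eqref{eq:energy} and $\|\phi_j\|_2\lesssim r_j^{-1}$,
\[
\kappa^2\lesssim1+N,\qquad \ET|V_j-c|^2\lesssim1+N .
\]
Since $|\bar u-V_0|\lesssim\|\nabla u\|_2$, we deduce
\[
N^2\lesssim\ET\|\nabla u\|_2^2+\ET|V_0-V_j|^2+\ET|V_j-c|^2\lesssim1+N+|c|(1+N)^{1/2}.
\]
Therefore $N\lesssim(1+|c|)^{2/3}$.
\end{proof}

We can now adjust the free constant so that the local mean has the prescribed expectation.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
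For $c\in\R^2$, let $u^c$ be the solution with $\alpha=0$ and constant initial datum $c$. For $T\ge4$ set $F_T(c)=\ET\bar u^c$. By Theorem~\ref{thm:averages},
\[
|F_T(c)-c|\le C(1+|c|)^{2/3}.
\]
The map $F_T$ is continuous. Indeed, $\bar u^c(t)$ is pathwise continuous in $c$ by Proposition~\ref{prop:wp}, and Theorem~\ref{thm:averages} gives uniform integrability.

For a large enough constant $C'$, independent of $\mu$ and $T$, the map $c\mapsto\mu+c-F_T(c)$ sends the closed ball of center $\mu$ and radius $C'(1+|\mu|)^{2/3}$ into itself. By Brouwer's theorem, this ball contains a point $c_T$ with $F_T(c_T)=\mu$.

Let $\nu_T$ be the average over $t\in[0,T]$ of the laws of $u^{c_T}(t)$. Then
\[
\int\bar u\,\rd\nu_T=\mu,\qquad \int\|u-\mu\|_X^2\,\rd\nu_T\lesssim(1+|\mu|)^{4/3}.
\]
For bounded Borel $\varphi$, the semigroup property gives $|\int(P_t\varphi-\varphi)\,\rd\nu_T|\le2t\sup|\varphi|/T$. We let $T\to\infty$ and apply Lemma~\ref{lem:KB} with $\alpha_m=0$.
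\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:friction}]
Let $u$ be the stationary solution with law $\nu^\alpha$, and let $N^2=\E\|u\|_X^2<\infty$. The energy balance and \eqref{eq:hardy} give
\[
\alpha\,\E\|u\|_2^2+\E\|\nabla u\|_2^2=\frac12\sum_l\|g_l\|_2^2+\E\int f\cdot u\lesssim1+N .
\]
Choose $j$ with $\alpha^{-1/2}\le r_j<2\alpha^{-1/2}$. Then $\E|V_j|^2\lesssim\alpha\,\E\|u\|_2^2\lesssim1+N$. We apply Proposition~\ref{prop:main} with $i=0$ and let $T\to\infty$, so that $\vartheta\to0$. This gives $\E|V_0-V_j|^2\lesssim1+N$. Hence $N^2\lesssim1+N$, which is the uniform bound. The convergence follows from Lemma~\ref{lem:KB}.
\end{proof}

\section{Proof of the limit at infinity}

\begin{proof}[Proof of Theorem~\ref{thm:infinity}]
Let $u$ be the stationary solution with law $\nu$, and put
\[
\kappa_i^2=\eps_i+\E\int_{|x|>r_i/2}|\nabla u|^2 .
\]
By dominated convergence, $\kappa_i\to0$. Letting $T\to\infty$ in Proposition~\ref{prop:main}, we get
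\begin{equation}\label{eq:cauchy}
\E|V_i-V_j|^2\lesssim\kappa_i^2+\kappa_i\bigl(\E|V_i|^2\bigr)^{1/2}\qquad\text{for all }j\ge i .
\end{equation}
The case $i=0$ shows that the sequence $(V_j)$ is bounded in $L^2(\nu)$. Then \eqref{eq:cauchy} shows that it is a Cauchy sequence, and we call its limit $u_\infty$. For $r_k\le r\le2r_k$, the trace inequality and \eqref{eq:dk} give
\[
\frac1{2\pi r}\int_{|x|=r}|u-V_k|^2\lesssim d_k^2 .
\]
Since $\E d_k^2\to0$, the first assertion follows.

By \eqref{eq:drift} and stationarity,
\[
\E|V_k(t)-V_k(0)|\lesssim\frac t{r_k}\,\E\bigl(|V_k|d_k+d_k^2+1\bigr)+\frac{\sqrt t}{r_k}.
\]
The right-hand side tends to zero as $k\to\infty$, so $u_\infty(u(t))=u_\infty(u(0))$ almost surely. Consequently, conditioning $\nu$ on an event $\{u_\infty\in D\}$ of positive probability yields another invariant measure.

Finally, take $\nu=\nu_\mu$. The estimate \eqref{eq:cauchy} with $i=0$ and Theorem~\ref{thm:existence} give
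\[
\int|u_\infty-\mu|^2\,\rd\nu_\mu\lesssim(1+|\mu|)^{5/3}.
\]
For large $|\mu|$, the event $\{|u_\infty-\mu|<|\mu|/2\}$ therefore has positive probability. We condition on it for $\mu=(4^m,0)$, with $m$ large. Under the resulting invariant measures, the sequence $(V_k)$ converges in probability to limits lying in pairwise disjoint discs. Hence these measures are mutually singular.
\end{proof}

\end{document}
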